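\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{question}[thm]{Question}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}

\DeclareMathOperator{\Trd}{Trd}
\DeclareMathOperator{\Nrd}{Nrd}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\ed}{ed}
\DeclareMathOperator{\cha}{char}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\Ltri}{\Lambda_{\mathrm{tri}}}
\newcommand{\Lbl}{\Lambda_{\mathrm{bl}}}


\begin{document}

\title{Division algebras of degree five in characteristic five are cyclic}
\author{Claude}
\date{Autonomous unpublished manuscript}

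\subjclass[2020]{Primary 16K20, 16K50, 12F10, 12F15}
\keywords{Cyclic algebras, $p$-algebras, Artin-Schreier extensions, purely inseparable extensions, symbol length, essential dimension.}

\begin{abstract}
We study the cyclicity problem for central division algebras of degree five. We prove that over an arbitrary field, such an algebra has a maximal subfield generated by a root of a trinomial $X^5+aX+b$, and that this root can be found by linear algebra. As a consequence, every central division algebra of degree five over a field of characteristic five is cyclic. This settles the cyclicity problem for $p$-algebras of degree $p$ when $p=5$ and shows that $\PGL_5$ has essential dimension two in characteristic five. In the other characteristics we prove that, if the center contains the fifth roots of unity, the algebra becomes cyclic over an extension of degree at most two and its Brauer class is a sum of two symbols.
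\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}
Let $D$ be a central division algebra of prime degree $p$ over a field $K$. Recall that $D$ is \emph{cyclic} if one of its maximal subfields is a cyclic extension of $K$. For $p=2$ any separable maximal subfield will do, and for $p=3$ cyclicity is a theorem of Wedderburn from 1921 (\cite{wedderburn}). Whether $D$ must be cyclic when $p\geq 5$ is a problem going back to Albert (see \cite[\S 1]{open} for a survey).

Of particular interest are the \emph{$p$-algebras}, where $\cha K=p$. Here Albert showed that $D$ is Brauer equivalent to a cyclic algebra, possibly of much larger degree, and that $D$ is itself cyclic as soon as it has a purely inseparable maximal subfield (\cite[Chapter VII]{albert_book}). By a theorem of Florence, the class of $D$ is a sum of at most $p-1$ classes of cyclic algebras of degree $p$ (\cite{florence}). On the other hand, there are noncyclic division $p$-algebras of degree $p^n$ for every $n\geq 2$ (\cite{amitsur_saltman}), and possible counterexamples of degree $p$ have been investigated by Rowen (\cite{rowen}). As far as we know, the problem for $p$-algebras has not been decided for any prime $p\geq5$. In this paper we decide it for $p=5$.

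\begin{thm}\label{thm:intro}
Let $K$ be a field of characteristic $5$. Then every central division algebra of degree $5$ over $K$ is cyclic.
\end{thm}

The closest earlier result is due to Brauer (\cite{brauer}). Using Tschirnhaus transformations, he found a noncentral element with central fifth power in an algebra of degree five, after extending the center by two quadratic equations and one cubic equation. Without extending the center, Haile showed how to make the reduced traces of an element and of its inverse vanish simultaneously (\cite{haile}). Cyclicity is also known in the presence of special splitting fields, namely metacyclic ones in characteristic $p$ (\cite{albert_note}) and dihedral ones (\cite{rowen_saltman}, \cite{matzri}).

We derive Theorem \ref{thm:intro} from a statement that holds in all characteristics (Theorem \ref{thm:main}): $D$ contains a noncentral root of a trinomial $X^5+aX+b\in K[X]$. In other words, the Bring--Jerrard reduction of the quintic, which for field extensions calls for auxiliary radicals, can be carried out inside $D$ with no extension of $K$ at all. In characteristic five such a trinomial is either purely inseparable or a twisted Artin-Schreier polynomial, and Albert's criteria apply.

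Here is the idea of the proof. Let $E=K(\xi)$ be a splitting field of degree five. Instead of looking for a single element of $D$, we look for a polynomial $P(T)$ of degree at most two, with coefficients of reduced trace zero in $D$, such that the matrix $P(\xi)\in D\otimes_K E\simeq M_5(E)$ is triangular with a single eigenvalue. This is a linear condition on $P$, and a dimension count provides a nontrivial solution. We call it a \emph{$\Lambda$-curve} (Definition \ref{defn:curve}). The second and third coefficients of the reduced characteristic polynomial of $P(T)$ are polynomials over $K$ of degree at most $4$ and $6$, and both vanish at $\xi$. So the former is zero, and the latter has a sixth zero which is rational over $K$. The value of $P$ at this zero is the element we want. Passing a rational curve through a closed point and taking the residual intersection is a classical device, used by Springer for quadrics (\cite{springer}) and by Coray for cubics (\cite{coray}). What makes it effective here is that the triangular matrices form a space so large that the curve can be taken to be a conic.

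The main results are collected in \S\ref{sec:main}. We study $\Lambda$-curves in \S\ref{sec:curves} and construct them in \S\ref{sec:construct}. In \S\ref{sec:quadratic} we apply the same construction to block matrices and cubic curves. It shows that when $K$ contains a primitive fifth root of unity, a single quadratic extension suffices to make $D$ cyclic, in place of Brauer's extension of degree up to twelve (Theorem \ref{thm:quadratic}). We do not decide whether this last quadratic extension can be avoided, and we prove nothing for $p\geq7$. Appendix \ref{app} contains proofs of the two criteria of Albert, so that Theorem \ref{thm:intro} depends only on textbook facts.

\section{Notations and Preliminaries}\label{sec:notn}
All algebras are finite dimensional over their centers. The Brauer group of $K$ is denoted by $\Br(K)$ and is written additively. We use the Skolem--Noether theorem and the following standard facts on a central division algebra $D$ of prime degree $p$ over $K$ (see \cite{albert_book} or \cite{gille_szamuely}).
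\begin{itemize}
\item Every $\theta\in D\setminus K$ generates a maximal subfield $K(\theta)$. This field has degree $p$ over $K$ and is its own centralizer. The minimal polynomial of $\theta$ is its reduced characteristic polynomial. Two elements of $D$ that do not commute generate $D$.
\item A field extension of $K$ of degree $p$ splits $D$ if and only if it embeds in $D$.
\item Restriction to a finite extension of degree prime to $p$ is injective on the $p$-torsion of the Brauer group. In particular, $D$ remains a division algebra over such an extension of $K$.
\end{itemize}

Except in the appendix, $D$ denotes a central division algebra of degree $5$ over $K$. We write the reduced characteristic polynomial of $\theta\in D$ as
\begin{align*}
X^5+c_1(\theta)X^4+c_2(\theta)X^3+c_3(\theta)X^2+c_4(\theta)X+c_5(\theta).
\end{align*}
Thus $c_1=-\Trd$ and $c_5=-\Nrd$. Each $c_i$ is a homogeneous polynomial of degree $i$, with coefficients in $K$, in the coordinates with respect to a basis of $D$. It can therefore be evaluated on $D\otimes_K R$ for any commutative $K$-algebra $R$, compatibly with homomorphisms in $R$. On a matrix algebra, $(-1)^ic_i$ is the sum of the principal $i\times i$ minors.

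We put
\begin{align*}
D_0=\ker(\Trd),\qquad Z=K\cap D_0,\qquad e=\dim_K Z.
\end{align*}
Then $\dim_K D_0=24$. We have $e=1$ if $\cha K=5$ and $e=0$ otherwise.

The symbol $T$ denotes a central variable, and $D_0[T]=D_0\otimes_K K[T]$. If $L/K$ is a field extension, $t\in L$ and $P=\sum a_jT^j\in D_0[T]$, then $P(t)$ denotes $\sum a_j\otimes t^j\in D_0\otimes_K L$.

\begin{remark}\label{rmk:degree}
Let $P\in D_0[T]$ have degree $d$ and leading coefficient $a_d$. Then $c_i(P)$ is an element of $K[T]$ of degree at most $id$. Its coefficient of $T^{id}$ is $c_i(a_d)$, and its value at $t\in L$ is $c_i(P(t))$.
\end{remark}

\section{Trinomial elements and de Moivre elements}\label{sec:elements}

\begin{defn}\label{defn:trinomial}
An element $\theta\in D\setminus K$ is said to be \emph{trinomial} if
\begin{align*}
c_1(\theta)=c_2(\theta)=c_3(\theta)=0,
\end{align*}
that is, if its minimal polynomial has the form $X^5+aX+b$.
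\end{defn}

\begin{defn}\label{defn:moivre}
Suppose $\cha K\neq5$. An element $\theta\in D\setminus K$ is said to be a \emph{de Moivre element} if
\begin{align*}
c_1(\theta)=c_3(\theta)=0,\qquad 5c_4(\theta)=c_2(\theta)^2,
\end{align*}
that is, if its minimal polynomial has the form $X^5-5uX^3+5u^2X-v$.
\end{defn}

The second family of quintics is the classical solvable one of de Moivre. We recall its Galois group.

\begin{lemma}\label{lem:moivre}
Suppose $K$ contains a primitive fifth root of unity $\zeta$, and let $\theta$ be a de Moivre element. Then the Galois closure of $K(\theta)/K$ is cyclic of degree $5$ or dihedral of degree $10$.
\end{lemma}
\begin{proof}
Embed $K(\theta)$ in an algebraic closure of $K$ and let $\rho,\rho'$ be the roots of $Y^2-\theta Y+u$. For $i\in\mathbb{Z}/5$ put $\theta_i=\zeta^i\rho+\zeta^{-i}\rho'$. Since $\rho\rho'=u$, we have
\begin{align*}
\prod_i(X-\theta_i)=X^5-5uX^3+5u^2X-(\rho^5+\rho'^5).
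\end{align*}
As $\theta_0=\theta$, this is the minimal polynomial of $\theta$. It is separable because $\cha K\neq 5$. A $K$-automorphism that sends $\theta_0$ to $\theta_j$ sends $\rho,\rho'$ to the roots $\zeta^j\rho,\zeta^{-j}\rho'$ of $Y^2-\theta_jY+u$, in some order. So it permutes the $\theta_i$ by $i\mapsto j+i$ or by $i\mapsto j-i$. The Galois group is therefore a transitive subgroup of the dihedral group of order $10$.
\end{proof}

\section{Main Results}\label{sec:main}
Our main theorem requires no hypothesis on the field.

\begin{thm}\label{thm:main}
Every central division algebra of degree $5$ over an arbitrary field contains a trinomial element.
\end{thm}
\begin{proof}
Combine Theorem \ref{thm:curve_trinomial} with Corollary \ref{cor:exists}(i).
\end{proof}

The cyclicity problem for $p$-algebras of prime degree reads as follows.

\begin{question}[see {\cite[\S1]{open}}]\label{question}
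Is every central division algebra of degree $p$ over a field of characteristic $p$ cyclic?
\end{question}

\begin{cor}\label{cor:cyclic}
Suppose $\cha K=5$. Then $D$ is generated by elements $x,z$ with
\begin{align}\label{eqn:symbol}
x^5-x=\alpha,\qquad z^5=\beta,\qquad zxz^{-1}=x+1
\end{align}
for some $\alpha\in K$ and $\beta\in K^\times$. Thus Theorem \ref{thm:intro} holds, and Question \ref{question} has a positive answer for $p=5$.
\end{cor}
\begin{proof}
By Theorem \ref{thm:main}, there are $\theta\in D\setminus K$ and $a\in K$ with $\theta^5+a\theta\in K$. Now apply Proposition \ref{prop:descent} and then Proposition \ref{prop:inseparable}.
\end{proof}

\begin{cor}
Over a field of characteristic $5$, every central division algebra of degree dividing $30$ is cyclic.
\end{cor}
\begin{proof}
Such an algebra is a tensor product of division algebras of distinct prime degrees among $2$, $3$ and $5$. Each factor is cyclic, by \cite{wedderburn} in degree $3$ and by Corollary \ref{cor:cyclic} in degree $5$. The tensor product of cyclic maximal subfields of the factors is a cyclic maximal subfield.
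\end{proof}

Recall that the essential dimension $\ed_k(\PGL_n)$ is the least $d$ such that every central simple algebra of degree $n$, over any field containing $k$, is defined over a subfield of transcendence degree at most $d$ over $k$. The general upper bound of \cite{lrrs} gives $\ed_k(\PGL_5)\leq 6$.

\begin{cor}\label{cor:ed}
If $k$ is a field of characteristic $5$, then $\ed_k(\PGL_5)=2$.
\end{cor}
\begin{proof}
A central simple algebra of degree $5$ is either split or a division algebra, and the algebra (\ref{eqn:symbol}) is defined over $k(\alpha,\beta)$. This gives the upper bound. The lower bound is well known. For independent variables $\alpha,\beta$, the relations (\ref{eqn:symbol}) define a division algebra over $\overline{k}(\alpha,\beta)$. If it were defined over a subfield $K_0$ of transcendence degree at most one over $k$, it would be defined over $K_0\overline{k}$, and hence split by Tsen's theorem.
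\end{proof}

In the remaining characteristics we obtain the following results, which are proved in \S\ref{sec:quadratic}.

\begin{thm}\label{thm:quadratic}
Suppose $\cha K\neq5$. Then there is an extension $K'/K$ of degree at most $2$ such that $D\otimes_KK'$ contains a de Moivre element. If $K$ contains a primitive fifth root of unity, then $D\otimes_KK'$ is cyclic.
\end{thm}

\begin{cor}\label{cor:length}
If $K$ contains a primitive fifth root of unity, then $D$ is Brauer equivalent to a tensor product of two symbol algebras of degree $5$.
\end{cor}

\begin{cor}\label{cor:closed}
Over a field with no quadratic extension, every central division algebra of degree $5$ is cyclic.
\end{cor}

\section{$\Lambda$-curves}\label{sec:curves}
Fix a field extension $E=K(\xi)$ of degree $5$ that splits $D$, for instance a copy of any maximal subfield. Let $f\in K[T]$ be the minimal polynomial of $\xi$. We also fix an isomorphism
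\begin{align}\label{eqn:split}
D\otimes_KE\simeq M_5(E).
\end{align}
It identifies $D_0\otimes_KE$ with the space of matrices of trace zero.

\begin{defn}\label{defn:curve}
Let $\Lambda$ be an $E$-subspace of $D_0\otimes_KE$ containing $Z\otimes_KE$. A \emph{$\Lambda$-curve of degree $d$} is a polynomial $P\in D_0[T]$ of degree $d$ such that
\begin{enumerate}[(i)]
\item $P(\xi)\in\Lambda$;
\item the leading coefficient of $P$ and all the values $P(t)$, $t\in K$, lie outside $K$.
\end{enumerate}
\end{defn}

\begin{defn}\label{defn:spaces}
We will use two choices of $\Lambda$.
\begin{enumerate}[(i)]
\item The space $\Ltri$ is the sum of $Z\otimes_KE$ and the space of strictly upper triangular matrices. Its dimension over $E$ is $10+e$.
\item If $\cha K\neq5$, the space $\Lbl$ consists of the matrices whose $(j,k)$-entry is zero unless $j\in\{1,2\}$ and $k\in\{3,4,5\}$. Its dimension over $E$ is $6$.
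\end{enumerate}
\end{defn}

\begin{lemma}\label{lem:divisible}
Let $P$ be a $\Ltri$-curve. Then $f$ divides $c_2(P)$ and $c_3(P)$ in $K[T]$.
\end{lemma}
\begin{proof}
The matrix $P(\xi)$ is upper triangular and all its diagonal entries are equal to some $\lambda\in E$, where $\lambda=0$ unless $\cha K=5$. In either case its characteristic polynomial is $(X-\lambda)^5=X^5-\lambda^5$. By Remark \ref{rmk:degree}, the polynomials $c_2(P),c_3(P)\in K[T]$ vanish at $\xi$.
\end{proof}

\begin{thm}\label{thm:curve_trinomial}
Let $P$ be a $\Ltri$-curve of degree $d\leq2$. Then either the leading coefficient of $P$ is trinomial, or $P(t)$ is trinomial for some $t\in K$.
\end{thm}
\begin{proof}
Let $a_d$ be the leading coefficient of $P$. By Definition \ref{defn:curve}, the elements $a_d$ and $P(t)$, $t\in K$, are noncentral and $c_1$ vanishes on them.

The polynomial $c_2(P)$ has degree at most $4$. By Lemma \ref{lem:divisible} it is divisible by $f$, which has degree $5$. Hence $c_2(P)=0$, and Remark \ref{rmk:degree} gives
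\begin{align*}
c_2(a_d)=0,\qquad c_2(P(t))=0\quad\text{for all }t\in K.
\end{align*}
It remains to consider $c_3$. There are two cases.
\begin{enumerate}[(i)]
\item \emph{Suppose $c_3(a_d)=0$.} Then $a_d$ is trinomial.
\item \emph{Suppose $c_3(a_d)\neq0$.} Then $c_3(P)$ is a nonzero polynomial of degree exactly $3d$, and it is divisible by $f$. This forces $d=2$ and
\begin{align*}
c_3(P)=c_3(a_2)\,f(T)\,(T-t)
\end{align*}
for some $t\in K$. So $c_3(P(t))=0$, and $P(t)$ is trinomial.\qedhere
\end{enumerate}
\end{proof}

\section{Constructing $\Lambda$-curves}\label{sec:construct}
Condition (i) of Definition \ref{defn:curve} is linear in $P$. We will see that condition (ii) holds for a nonscalar solution of least degree.

\begin{thm}\label{thm:exists}
Let $\Lambda$ be an $E$-subspace of $D_0\otimes_KE$ of dimension $r$ containing $Z\otimes_KE$, and let $m\geq0$ be an integer with
\begin{align}\label{eqn:count}
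24(m+1)-5(24-r)>e(m+1).
\end{align}
Then there exists a $\Lambda$-curve of degree at most $m$.
\end{thm}
\begin{proof}
Let $V$ be the kernel of the $K$-linear map
\begin{align*}
\{P\in D_0[T] : \deg P\leq m\}\longrightarrow (D_0\otimes_KE)/\Lambda,\qquad P\longmapsto P(\xi)\bmod\Lambda.
\end{align*}
Over $K$, the source has dimension $24(m+1)$ and the target has dimension $5(24-r)$. The polynomials of degree at most $m$ with coefficients in $Z$ form a subspace $V_0\subseteq V$ of dimension $e(m+1)$. By (\ref{eqn:count}), we have $V\neq V_0$.

Choose $P\in V\setminus V_0$ of least degree $d$, and let $a_d$ be its leading coefficient. We check condition (ii) of Definition \ref{defn:curve}. If $a_d\in K$, then $a_d\in Z$, and $P-a_dT^d$ is an element of $V\setminus V_0$ of smaller degree. This is impossible.

Next suppose that $P(t)\in K$ for some $t\in K$. Then $P(t)\in Z$. Write
\begin{align*}
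P=P(t)+(T-t)Q,\qquad Q\in D_0[T].
\end{align*}
Since $\xi\neq t$ and $\Lambda$ is an $E$-subspace containing $Z\otimes_KE$, we get
\begin{align*}
Q(\xi)=(\xi-t)^{-1}\bigl(P(\xi)-P(t)\bigr)\in\Lambda.
\end{align*}
So $Q\in V$. Moreover $Q\notin V_0$, because $P\notin V_0$. As $\deg Q<d$, this again contradicts the choice of $P$.
\end{proof}

\begin{cor}\label{cor:exists}
\begin{enumerate}[(i)]
\item There exists a $\Ltri$-curve of degree at most $2$.
\item If $\cha K\neq5$, there exists a $\Lbl$-curve of degree at most $3$.
\end{enumerate}
\end{cor}
\begin{proof}
For (i), take $m=2$ and $r=10+e$. Then (\ref{eqn:count}) reads $2+5e>3e$. For (ii), take $m=3$, $r=6$ and $e=0$. Then (\ref{eqn:count}) reads $6>0$.
\end{proof}

This completes the proof of Theorem \ref{thm:main}.

\begin{remark}
The construction is explicit. Take $\xi\in D\setminus K$ and view $D$ as a right vector space over $E=K(\xi)$, with basis $v_1,\dots,v_5$. An isomorphism (\ref{eqn:split}) is obtained by letting $a\otimes\mu$ act as $v\mapsto av\mu$. For $P=a_0+a_1T+a_2T^2\in D_0[T]$, the condition $P(\xi)\in\Ltri$ says that there is $\lambda\in E$ with
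\begin{align*}
a_0v_j+a_1v_j\xi+a_2v_j\xi^2\in v_j\lambda+v_1E+\dots+v_{j-1}E,\qquad 1\leq j\leq5.
\end{align*}
A trinomial element is found by solving this linear system over $K$ and dividing $c_3(P)$ by $f$.
\end{remark}

\begin{remark}
For a division algebra of odd prime degree $n$, the same count with triangular matrices produces a curve of degree at most $(n-1)/2$. For $n=3$ the polynomial $c_2(P)$ then has degree at most $2$ and so vanishes. This recovers the noncentral element with central cube that underlies Wedderburn's theorem. For $n=7$ we still get $c_2(P)=0$. However, $c_3(P)/f$ may now be quadratic, and a trinomial element would require $c_4$ and $c_5$ to vanish as well.
\end{remark}

\section{Cyclicity over a quadratic extension}\label{sec:quadratic}
In this section we assume $\cha K\neq5$, so that $f$ is separable. The space $\Lbl$ is smaller than $\Ltri$, but it forces the coefficients $c_i(P)$ to vanish to higher order. The estimate below is familiar from the theory of parabolic Higgs fields.

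\begin{lemma}\label{lem:order}
Let $P$ be a $\Lbl$-curve. Then $f^{\lceil i/2\rceil}$ divides $c_i(P)$ for $1\leq i\leq5$.
\end{lemma}
\begin{proof}
Using (\ref{eqn:split}), view $P$ as a matrix $(P_{jk})$ over $E[T]$. Put $I=\{1,2\}$ and $J=\{3,4,5\}$. Since $P(\xi)\in\Lbl$, the entry $P_{jk}$ is divisible by $T-\xi$ unless $(j,k)\in I\times J$.

The polynomial $c_i(P)$ is a signed sum of products $\prod_{j\in S}P_{j,\pi(j)}$, where $S$ is a set of $i$ indices and $\pi$ is a permutation of $S$. Such a permutation moves as many indices from $I$ to $J$ as from $J$ to $I$. So at most $\lfloor i/2\rfloor$ of the pairs $(j,\pi(j))$ lie in $I\times J$, and $(T-\xi)^{\lceil i/2\rceil}$ divides $c_i(P)$. The lemma follows because $c_i(P)\in K[T]$ and $\xi$ is a simple root of the irreducible polynomial $f$.
\end{proof}

We will also need two known results.

\begin{thm}[Rowen--Saltman, \cite{rowen_saltman}]\label{thm:rs}
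Let $n$ be odd and let $F$ be a field containing a primitive $n$-th root of unity. A central division algebra of degree $n$ over $F$ that is split by a dihedral Galois extension of degree $2n$ is cyclic.
\end{thm}

\begin{thm}[Rosset--Tate, \cite{rosset_tate}]\label{thm:rt}
Let $F$ be a field containing a primitive $n$-th root of unity and let $F'/F$ be a separable extension of degree $m$. The corestriction to $F$ of a symbol algebra of degree $n$ over $F'$ is Brauer equivalent to a tensor product of at most $m$ symbol algebras of degree $n$.
\end{thm}

\begin{proof}[Proof of Theorem \ref{thm:quadratic}]
By Corollary \ref{cor:exists}(ii), there is a $\Lbl$-curve $P$ of degree $d\leq3$. Its leading coefficient $a_d$ has nonzero reduced norm, since $D$ is a division algebra. So $c_5(P)$ is a nonzero polynomial of degree $5d$. By Lemma \ref{lem:order} it is divisible by $f^3$. Therefore $d=3$ and
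\begin{align}\label{eqn:norm}
c_5(P)=c_5(a_3)f^3.
\end{align}
The polynomial $c_3(P)$ has degree at most $9$ and is divisible by $f^2$, so it is zero. The polynomial $5c_4(P)-c_2(P)^2$ has degree at most $12$ and is also divisible by $f^2$. Thus
\begin{align*}
c_1(P)=c_3(P)=0,\qquad 5c_4(P)-c_2(P)^2=f^2h
\end{align*}
for some $h\in K[T]$ of degree at most $2$. There are two cases.
\begin{enumerate}[(i)]
\item \emph{Suppose the coefficient of $T^2$ in $h$ is zero.} By Remark \ref{rmk:degree}, we have $c_3(a_3)=0$ and $5c_4(a_3)=c_2(a_3)^2$. So $\theta=a_3$ is a de Moivre element, and we take $K'=K$.
\item \emph{Suppose $h$ has degree $2$.} Let $t$ be a root of $h$, and put $K'=K(t)$ and $\theta=P(t)$. Then $\theta$ satisfies the equations of Definition \ref{defn:moivre} in the division algebra $D\otimes_KK'$. Since $[K':K]\leq2$, we have $f(t)\neq0$, and (\ref{eqn:norm}) shows that $\theta\neq0$. As $\theta$ has reduced trace zero and $\cha K\neq5$, it is noncentral. So it is a de Moivre element.
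\end{enumerate}

Now assume that $K$ contains a primitive fifth root of unity. The Galois closure of $K'(\theta)/K'$ splits $D\otimes_KK'$. By Lemma \ref{lem:moivre}, either $K'(\theta)/K'$ is cyclic or this closure is dihedral of degree $10$. In the first case we are done, and in the second we apply Theorem \ref{thm:rs}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:length}]
By Theorem \ref{thm:quadratic} and Kummer theory, $D\otimes_KK'$ is a symbol algebra $(\alpha,\beta)$ of degree $5$. We may assume $[K':K]=2$. Note that any multiple of the class of a symbol algebra is again such a class.

If $K'/K$ is separable, then $2[D]$ is the corestriction of $[(\alpha,\beta)]$, which is a sum of two symbols by Theorem \ref{thm:rt}. Hence so is $[D]=3\cdot2[D]$. If $K'/K$ is inseparable, then $\alpha^2,\beta^2\in K$. The $5$-torsion classes $4[D]$ and $[(\alpha^2,\beta^2)]$ of $\Br(K)$ agree over $K'$, so they are equal. Hence $[D]=4\cdot4[D]$ is a single symbol.
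\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:closed}]
In characteristic $5$ this is contained in Corollary \ref{cor:cyclic}. Otherwise the fifth roots of unity generate a cyclic extension of $K$ of degree dividing $4$. It is trivial because $K$ has no quadratic extension. Theorem \ref{thm:quadratic} now applies with $K'=K$.
\end{proof}

\appendix
\section{Two cyclicity criteria for $p$-algebras}\label{app}
In this appendix, $K$ is a field of characteristic $p>0$ and $D$ is a central division algebra of degree $p$ over $K$. Both propositions are in substance due to Albert (\cite{albert_note}, \cite[Chapter VII]{albert_book}).

\begin{prop}\label{prop:descent}
Suppose that $\theta^p+a\theta\in K$ for some $\theta\in D\setminus K$ and $a\in K$. Then there exists $z\in D\setminus K$ with $z^p\in K$.
\end{prop}
\begin{proof}
If $a=0$, take $z=\theta$. Assume $a\neq0$, and let $K'=K(\omega)$ where $\omega^{p-1}=-a$. The extension $K'/K$ is Galois, and $\chi(\sigma)=\sigma(\omega)/\omega$ defines an injective homomorphism from $\Gamma=\Gal(K'/K)$ to $\mathbb{F}_p^\times$. In particular $m=|\Gamma|$ is prime to $p$, and $D'=D\otimes_KK'$ is a division algebra. The group $\Gamma$ acts on $D'$ through the second factor.

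The element $x=\theta/\omega$ of $D'$ is noncentral and satisfies
\begin{align*}
x^p-x=(\theta^p+a\theta)/\omega^p\in K'.
\end{align*}
So $L=K'(x)$ is an Artin-Schreier extension of $K'$. By the Skolem--Noether theorem, there is $y\in D'^\times$ with $yxy^{-1}=x+1$. The element $\beta=y^p$ commutes with $x$ and $y$, so it lies in $K'^\times$. For an integer $i$ prime to $p$, the elements of $D'^\times$ that conjugate $x$ to $x+i$ are the products $uy^i$ with $u\in L^\times$, and
\begin{align}\label{eqn:power}
(uy^i)^p=N_{L/K'}(u)\,\beta^i.
\end{align}
Put $N=N_{L/K'}(L^\times)$. This group contains $K'^{\times p}$.

Let $\sigma\in\Gamma$. Since $\sigma(x)=\chi(\sigma)^{-1}x$, applying $\sigma$ to the relation $yxy^{-1}=x+1$ gives $\sigma(y)x\sigma(y)^{-1}=x+\chi(\sigma)$. By (\ref{eqn:power}),
\begin{align}\label{eqn:modnorm}
\sigma(\beta)\equiv\beta^{\chi(\sigma)}\pmod N.
\end{align}
Choose integers $n_\sigma$ representing $\chi(\sigma)^{-1}\in\mathbb{F}_p^\times$ and set
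\begin{align*}
\gamma=\prod_{\sigma\in\Gamma}\sigma(\beta)^{n_\sigma}.
\end{align*}
By (\ref{eqn:modnorm}), we have $\gamma\equiv\beta^m\pmod N$. So (\ref{eqn:power}) gives $\gamma=(uy^m)^p$ for some $u\in L^\times$. The element $uy^m$ does not commute with $x$, so it generates a maximal subfield of $D'$. Hence $M=K'(\gamma^{1/p})$ has degree $p$ over $K'$ and splits $D$.

For $\tau\in\Gamma$ we have $n_\sigma\equiv\chi(\tau)n_{\tau\sigma}\pmod p$, and therefore
\begin{align*}
\tau(\gamma)\equiv\gamma^{\chi(\tau)}\pmod{K'^{\times p}}.
\end{align*}
Thus $M$ contains the $p$-th root of every conjugate of $\gamma$, so $M/K$ is normal. Its automorphism group is isomorphic to $\Gamma$, and the fixed field $M_0$ is purely inseparable of degree $p$ over $K$. Since $M$ splits $D$ and $[M:M_0]=m$ is prime to $p$, the field $M_0$ splits $D$. So $M_0$ embeds in $D$, and we take for $z$ the image of a generator.
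\end{proof}

\begin{prop}\label{prop:inseparable}
Suppose that $z\in D\setminus K$ and $z^p\in K$. Then there exists $x\in D$ with $zxz^{-1}=x+1$ and $x^p-x\in K$. The elements $x$ and $z$ generate $D$, and $K(x)$ is a cyclic maximal subfield.
\end{prop}
\begin{proof}
Let $\delta(y)=zy-yz$. Then $\delta\neq0$, whereas $\delta^p(y)=z^py-yz^p=0$ for all $y\in D$. So there is $y\in D$ such that $w=\delta(y)$ is nonzero and $\delta(w)=0$. Put $x=yw^{-1}z$. As $w$ commutes with $z$, we get $\delta(x)=z$, that is, $zxz^{-1}=x+1$.

In particular $x$ and $z$ do not commute, so they generate $D$. The element $x^p-x$ commutes with both and hence lies in $K$. Finally, conjugation by $z$ is an automorphism of order $p$ of the maximal subfield $K(x)$.
\end{proof}

\end{document}
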